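\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\e{\varepsilon}
\def\l{\lambda}
\def\m{{\mathfrak m}}
\def\La{{\mathcal L}}
\def\Ea{{\mathcal E}}
\def\Fa{{\mathcal F}}
\def\Wa{{\mathcal W}}
\def\op{{\rm op}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}

\title{Topological expansion of the matrix $\Phi^4$ field in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Euclidean $\Phi^4$ field on the plane, with values in
the $N\times N$ Hermitian matrices, has a large $N$ limit at small
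coupling, and that this limit is the convergent sum of the planar
Feynman diagrams. More precisely, the correlation functions expand to
all orders in $1/N^2$, the coefficients are the sums of the diagrams of
given genus, and the optimally truncated expansion has an exponentially
small error. The range of couplings and all the estimates are
independent of the ultraviolet cutoff and of the volume. As an
application we obtain an interacting Euclidean invariant field of
bounded operators in a tracial probability space.
\end{abstract}

\maketitle

\section*{Introduction}

In 1974, 't Hooft \cite{Ho74} observed that the Feynman diagrams of a
field with values in $N\times N$ matrices are weighted by $N^{-2g}$,
where $g$ is their genus. This suggests that such a quantum field
converges, as $N$ goes to infinity, to a theory described by its planar
diagrams. The argument is formal, since for a given $N$ the perturbation
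series diverges.

For integrals over finitely many matrices \cite{BIPZ}, the prediction is
now a theorem at small coupling, see \cite{EM,GM} for Hermitian matrices
and \cite{CGM,GN} for unitary ones. It is also established for strongly
coupled gauge theories on a lattice of fixed mesh \cite{Ch,CJ,Le}. In the
continuum, large $N$ limits are known for the exactly solvable
two-dimensional Yang--Mills measure \cite{Lv,Da}. They are known as well
for the {\it vector} valued $\Phi^4$ field \cite{Ku,SSZZ}, whose limit is
Gaussian; see the survey \cite{Sh}.

We consider here the simplest matrix field which needs to be
renormalized. Let $1/\e$ and $L$ be positive integers and let
$\Lambda=(\e\Z/L\Z)^2$. We write $\int$ for $\e^2\sum_{x\in\Lambda}$,
$\Delta$ for the lattice Laplacian, $G$ for the kernel of
$(1-\Delta)^{-1}$, and $\tr=N^{-1}\Tr$. For $\l\ge0$, the model is the
probability measure on the Hermitian matrices $(\Phi(x))_{x\in\Lambda}$
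given by
\begin{equation}\label{model}
\mu^{N,\Lambda}_\l(d\Phi)\propto\exp\Big\{-N^2\int\Big(\frac12
\tr\big(\Phi\,(1-\Delta)\Phi\big)+\frac\l4V(\Phi)\Big)\Big\}\,d\Phi ,
\end{equation}
where $V$ is, up to a constant, the Wick ordered fourth power,
$$V(X)=\tr X^4-4\sigma\tr X^2-2\sigma(\tr X)^2,\qquad\sigma=G(0).$$
The constant $\sigma$ diverges like $\log(1/\e)$. The matrix $\Phi^4_2$
field is obtained by letting $\e\to0$ and $L\to\infty$ with $N$ fixed.

Both ends of 't Hooft's correspondence have been studied. For fixed $N$,
the field can be constructed by the classical methods \cite{GJ}, but
their estimates deteriorate with the number of components. At
$N=\infty$, the number of diagrams grows only exponentially \cite{KNN}.
This was used to sum planar series, even in dimension four
\cite{Ho82,Ri}, and more recently Chandra, Hairer and Peev \cite{CHP}
developed a solution theory for singular stochastic equations driven by
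free noise. To our knowledge, the link between the two ends has remained
open. The theorems on finitely many matrices apply on each lattice, but
in a range of $\l$ which shrinks with $\e$. Those on convex potentials
\cite{GS} do not help, because the counterterm destroys convexity.

We shall give a positive answer to the three questions below, for all
$\l$ in an interval which does not depend on $N$, $\e$ or $L$.
\begin{enumerate}
\item Do the correlation functions of the continuum field converge as
$N$ goes to infinity?
\item Is their limit the sum of the planar diagrams?
\item Are the corrections given by the diagrams of higher genus?
\end{enumerate}

For a real function $f\in C_c(\R^2)$, put
$\Phi(f)=\e^2\sum_{x\in\e\Z^2}f(x)\Phi(x)$, where $\Phi$ is extended
periodically. An {\bf observable} of degree $r$ is a product of $b$
normalized traces
\begin{equation}\label{obs}
O(\Phi)=\prod_{i=1}^b\tr\big(\Phi(f_{r_{i-1}+1})\cdots\Phi(f_{r_i})\big),
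\qquad0=r_0<\cdots<r_b=r.
\end{equation}
A {\bf diagram} $\m$ of $O$ is a ribbon graph with $b$ root vertices,
whose half-edges are labelled by $1,\dots,r$ in the cyclic orders given by
the traces, and with a number $k(\m)$ of unlabelled vertices of valence
four. We require that every connected component contain a root vertex and
that no edge join a quartic vertex to itself. We set
$$g(\m)=(\text{sum of the genera of the components})+b
-(\text{number of components}),$$
which is the genus when $b=1$. Attach a point $x_j\in\Lambda$ to the
half-edge $j$, and a point to each quartic vertex. The {\bf amplitude}
$I^\Lambda(\m)$ is the integral over all these points of
$\prod_jf_j(x_j)\prod G(y-y')$, with one factor $G$ for each edge, $y$ and
$y'$ being the points attached to its ends. Finally,
\begin{equation}\label{series}
O^\Lambda_g(\l)=\sum_{\m:\,g(\m)=g}(-\l)^{k(\m)}I^\Lambda(\m).
\end{equation}

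Our main result reads as follows.

\begin{theorem}\label{main}
There exists $\l_0>0$ with the following property. For every observable
$O$, the series \eqref{series} converge absolutely for $|\l|\le\l_0$, and
there are constants $C,c>0$, depending only on $O$, such that
$$\Big|\mu_\l^{N,\Lambda}(O)-\sum_{g<h}N^{-2g}O^\Lambda_g(\l)\Big|
\le C\Big(\frac{(2h)!}{N^{2h}}+e^{-cN}\Big)$$
for all $\l\in[0,\l_0]$, all integers $1\le h\le N$ and all lattices
$\Lambda$.
\end{theorem}

The right hand side is exponentially small in $N$ when
$h=\lceil N/2\rceil$. Since it does not depend on $\Lambda$, we can remove
both cutoffs before letting $N$ grow. Let $O_g(\l)$ be the series
\eqref{series} in which the integrals are taken over $\R^2$ and $G$ is the
Green function of $1-\Delta$ on $\R^2$.

\begin{theorem}\label{maincont}
The series $O_g(\l)$ converge absolutely for $|\l|\le\l_0$, and for
$\l\in[0,\l_0]$ and $1\le h\le N$,
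$$\limsup_{\e\to0,\ L\to\infty}
\Big|\mu_\l^{N,\Lambda}(O)-\sum_{g<h}N^{-2g}O_g(\l)\Big|
\le C\Big(\frac{(2h)!}{N^{2h}}+e^{-cN}\Big).$$
In particular, the correlation functions of any continuum and infinite
volume limit of \eqref{model} converge to the planar sums $O_0(\l)$ as
$N\to\infty$.
\end{theorem}

The strategy comes from the work of Collins, Guionnet and Maurel-Segala
\cite{CGM} on unitary integrals, and from its Gaussian predecessor
\cite{GM}. The model and its formal expansion satisfy the same
Schwinger--Dyson equation. The formal solution converges, and for small
parameters the equation has only one solution. In \cite{CGM}, uniqueness
rests on the fact that all the matrices have norm at most one. No such
bound is available here, as the field is a distribution whose powers must
be renormalized.

We get around this difficulty by a stability estimate in which operator
norms are required for only {\it one} of the two solutions, in the manner
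of weak--strong uniqueness theorems for partial differential equations.
The formal solution, truncated at an order proportional to $N$, is
realized as a random field $\Psi$. We show that the renormalized Hessian
of the interaction at $\Psi$ is bounded, locally in space, outside an
event of probability $e^{-cN}$. The quartic term of the action controls
everything else, so that no prior information on the measure
\eqref{model} is needed.

Several tools are borrowed. The Langevin form of the Schwinger--Dyson
equation and its solution by trees are due to Parisi and Wu \cite{PW}, and
were applied to large $N$ theories in \cite{GrH}. Subtracting an explicit
process from the solution is the idea of Da Prato and Debussche
\cite{DD}. Weighted energy estimates were developed in \cite{MW,GH} and,
for vector models, in \cite{SSZZ}. Stochastic quantization was used in
\cite{SZZ} to show that the scalar perturbation series is asymptotic. Our
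way of bounding norms, by comparing high moments with those of one
Gaussian matrix, is in the spirit of \cite{HT}, and the trace method for
maps of the form $D\mapsto\sum X_iDX_i^*$ appears in \cite{Ha}.

After fixing the notations in section \ref{secnot}, we solve the
Schwinger--Dyson equation formally in section \ref{secformal} and bound
its diagrams in section \ref{seccomb}. Section \ref{secnorm} contains the
operator norm estimates and section \ref{secstab} the stability theorem.
Theorem \ref{main} is deduced in section \ref{secasym}. In section
\ref{seccont} we prove Theorem \ref{maincont} and describe the limiting
field as an object of free probability.

\section{Notations}\label{secnot}

The letter $A$ stands for a universal constant, which may increase from
line to line. The constants $C,c>0$ may depend on the observable and on an
exponent $q$ introduced below. None of them depends on $N$, $\Lambda$ or
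$\l$. The universal constant $\l_0\le1$ will be decreased finitely many
times.

\subsection{Fields}
Let $\Fa$ be the space of maps from $\Lambda$ to the Hermitian matrices,
with the scalar product $\langle D,D'\rangle=\int\tr(DD')$. We put
$$\|D\|_p=\Big(\int\tr|D|^p\Big)^{1/p},\qquad
\|D\|_{H^s}^2=\langle D,(1-\Delta)^sD\rangle .$$
The norms $\|\cdot\|_p$ satisfy H\"older's inequality. With
$\nabla_iD(x)=\e^{-1}(D(x+\e e_i)-D(x))$, we have
$\|D\|_{H^1}^2=\|D\|_2^2+\sum_i\|\nabla_iD\|_2^2$. Operator norms are
denoted by $\|\cdot\|_\op$ and norms of random variables by
$\|\cdot\|_{L^p}$. The distance on $\Lambda$ is $\e$ times the graph
distance. The {\bf cells} $Q_a=\Lambda\cap(a+[0,1)^2)$, $a\in(\Z/L\Z)^2$,
form a partition of $\Lambda$ into sets of volume one.

We identify a test function with its periodization on $\Lambda$, and we
set $|f|=\|f\|_1+\|f\|_{10/9}$. For $f\in C_c(\R^2)$, this quantity is
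bounded uniformly in $\Lambda$.

\subsection{Kernels}
Let $p_t\ge0$ be the kernel of $e^{t\Delta}$. It has integral one, and
Fourier series give $\|p_t\|_\infty\le A(1+1/t)$. Hence
$\|p_t\|_u\le A(1+1/t)^{1-1/u}$ for $u\ge1$. The kernel of
$(1-\Delta)^{-s}$ is
$$G_s=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}e^{-t}p_t\,dt\ge0,$$
so that $\|G_s\|_u$ is bounded uniformly in $\Lambda$ as soon as
$s>1-1/u$. We shall use, with $G=G_1$,
\begin{equation}\label{kernels}
\|G\|_u\le A\quad(1\le u\le10),\qquad\|G_{3/4}\|_3\le A,\qquad
\|G_{1/8}\|_{10/9}\le A.
\end{equation}

\subsection{Gaussian matrices}
Let $W_N$ be a GUE matrix, with covariance
$\E[(W_N)_{ij}(W_N)_{kl}]=N^{-1}\delta_{il}\delta_{jk}$. Wick's formula
gives
$$\E\prod_i\tr W_N^{\ell_i}=\sum_\pi w_N(\pi),$$
where $\pi$ runs over the pairings of the $\ell=\sum_i\ell_i$ letters and
each weight $w_N(\pi)$ is a power of $N$. The standard tail bound
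$\mathbb P(\|W_N\|_\op\ge A+t)\le e^{-Nt^2/2}$ (see \cite{AGZ}) yields
\begin{equation}\label{gue}
\sum_\pi w_N(\pi)\le\E\|W_N\|_\op^\ell\le A^\ell
\qquad\text{if }\ell\le10N.
\end{equation}
For arbitrary $\ell$, the same quantities are bounded by a constant which
depends only on $\ell$.

\section{The Schwinger--Dyson equation and its formal solution}
\label{secformal}

\subsection{The equation}
The gradient of $\frac14\int V(\Phi)$ in $\Fa$ is
$$\wick{\Phi^3}=\Phi^3-2\sigma\Phi-\sigma\tr\Phi ,$$
where scalars are identified with multiples of the identity. Let
$\nabla_\Fa$ and $\Delta_\Fa$ be the gradient and the Laplacian of the
Euclidean space $\Fa$, and set
$$\La_0=N^{-2}\Delta_\Fa-\langle(1-\Delta)\Phi,\nabla_\Fa\rangle,\qquad
\La_1=-\langle\wick{\Phi^3},\nabla_\Fa\rangle .$$
An integration by parts shows that $\mu=\mu^{N,\Lambda}_\l$ satisfies the
Schwinger--Dyson equation
\begin{equation}\label{SD}
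\mu(\La_0F+\l\La_1F)=0\qquad\text{for all polynomials }F\text{ on }\Fa.
\end{equation}
It expresses the invariance of $\mu$ under the diffusion
\begin{equation}\label{lang}
d\Phi=-\big((1-\Delta)\Phi+\l\wick{\Phi^3}\big)dt+\sqrt2N^{-1}dB,
\end{equation}
where $B$ is a standard Brownian motion in $\Fa$, which we take indexed by
$\R$. This is a finite dimensional gradient diffusion whose potential is
confining and has a Hessian bounded from below. It therefore has global
strong solutions, and it preserves $\mu$.

A {\bf formal solution} of \eqref{SD} is a sequence $(\nu_k)_{k\ge0}$ of
linear forms on polynomials such that, with $\nu_{-1}=0$,
\begin{equation}\label{SDf}
\nu_k(1)=1_{k=0},\qquad\nu_k(\La_0F)=-\nu_{k-1}(\La_1F).
\end{equation}

\begin{lemma}\label{uniq}
The relations \eqref{SDf} for $k\le n$ determine $\nu_0,\dots,\nu_n$.
Their solution is given by the formal series
\begin{equation}\label{feyn}
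\sum_k\l^k\nu_k(F)=\frac{\mu_0^{N,\Lambda}\big(Fe^{-\l N^2\int V/4}\big)}
{\mu_0^{N,\Lambda}\big(e^{-\l N^2\int V/4}\big)} .
\end{equation}
\end{lemma}

\begin{proof}
The Ornstein--Uhlenbeck operator $\La_0$ is diagonal in a basis of Hermite
polynomials, and its kernel consists of the constants. Every polynomial is
thus the sum of a constant and of some $\La_0F$, and uniqueness follows by
induction on $k$. The series \eqref{feyn} satisfies \eqref{SDf} by
Gaussian integration by parts, order by order.
\end{proof}

\subsection{Solution by trees}
Let $Z(t)=\sqrt2N^{-1}\int_{-\infty}^te^{-(t-s)(1-\Delta)}dB_s$ be the
stationary solution of \eqref{lang} for $\l=0$. Its covariance is
\begin{equation}\label{cov}
\E[Z_{ij}(t,x)Z_{kl}(t',y)]=\frac{\delta_{il}\delta_{jk}}N
\int_{|t-t'|}^\infty e^{-s}p_s(x-y)\,ds .
\end{equation}
The last integral lies between $0$ and $G(x-y)$.

A {\bf tree} is either a leaf $\bullet$ or an ordered triple
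$T=(T_1,T_2,T_3)$ of trees, joined at an inner vertex. We write $|T|$ for
the number of inner vertices. There are at most $7^k$ trees with $|T|=k$,
and each has $2k+1$ leaves. We define $\Phi_\bullet=Z$ and
$$\Phi_T(t)=\int_0^\infty e^{-s(1-\Delta)}\,
\wick{\Phi_{T_1}\Phi_{T_2}\Phi_{T_3}}(t-s)\,ds .$$
Here, with $\eta_i=1$ if $T_i=\bullet$ and $\eta_i=0$ otherwise,
\begin{equation}\label{wick3}
\wick{\Phi_{T_1}\Phi_{T_2}\Phi_{T_3}}=\Phi_{T_1}\Phi_{T_2}\Phi_{T_3}
-\sigma\big(\eta_1\eta_2\Phi_{T_3}+\eta_2\eta_3\Phi_{T_1}
+\eta_1\eta_3\tr\Phi_{T_2}\big).
\end{equation}
By \eqref{cov}, this amounts to writing the product in matrix entries and
taking the Wick product of the entries which come from the factors with
$T_i=\bullet$. These processes are stationary, adapted, and have moments of
all orders. They are continuously differentiable in time when
$T\ne\bullet$. The sum $\Phi_k=\sum_{|T|=k}\Phi_T$ is Hermitian, because
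taking adjoints reflects the trees.

For $n\ge0$, the {\bf truncated solution} and its {\bf remainder} are
$$\Psi=\sum_{k=0}^n(-\l)^k\Phi_k,\qquad
R=\l\sum_{j=n}^{3n}(-\l)^jR_j ,$$
where $R_j$ is the sum of the products \eqref{wick3} over the triples with
$|T_i|\le n$ and $\sum_i|T_i|=j$.

\begin{proposition}\label{trees}
The process $\Psi$ satisfies
\begin{equation}\label{langpsi}
d\Psi=-\big((1-\Delta)\Psi+\l\wick{\Psi^3}-R\big)dt+\sqrt2N^{-1}dB .
\end{equation}
For every polynomial $F$ and every $k\le n$, the coefficient of $\l^k$ in
$\E F(\Psi(t))$ is $\nu_k(F)$.
\end{proposition}

\begin{proof}
Multiply \eqref{wick3} by $(-\l)^{\sum|T_i|}$ and sum over all triples
with $|T_i|\le n$. The result is $\wick{\Psi^3}$. For $T\neq\bullet$ we
have
$\partial_t\Phi_T=-(1-\Delta)\Phi_T+\wick{\Phi_{T_1}\Phi_{T_2}\Phi_{T_3}}$.
The triples with $\sum|T_i|<n$ thus appear in the drift of $\Psi$, and the
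others make up $R$. This is \eqref{langpsi}. It\^o's formula and
stationarity then give
$$\E\big[(\La_0F+\l\La_1F)(\Psi)+\langle R,\nabla_\Fa F(\Psi)\rangle\big]
=0.$$
This is an identity between polynomials in $\l$, and $R$ is divisible by
$\l^{n+1}$. We obtain \eqref{SDf} for $k\le n$, and Lemma \ref{uniq}
applies.
\end{proof}

\section{Combinatorics}\label{seccomb}

We bound here the expectations of products of the fields $\Phi_T$, and
then the diagrams of the introduction. What matters is that the bound on
an amplitude does not depend on the genus. The sum over all genera is then
taken care of by \eqref{gue}.

\subsection{Expectation of a word}
Consider finitely many {\bf base vertices}, placed at points
$x_1,x_2,\dots$ of $\Lambda$ which need not be distinct, and attach at
most three trees to each of them. A tree $T$ attached to the $i$-th base
vertex stands for the matrix $\Phi_T(t,x_i)$, the time $t$ being fixed.
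Let $\Wa$ be a product of normalized traces of words in these matrices, in
which each of them is used once. We denote by $\wick\Wa$ the expression
obtained by taking, at each base vertex, the Wick product of the entries
which come from the trees $\bullet$ attached to it. Let $k$ be the total
number of inner vertices and $\ell$ the total number of leaves.

\begin{lemma}\label{word}
We have $\E\,\wick\Wa=\sum_\pi w_N(\pi)\,a_\pi(x_1,x_2,\dots)$. The sum
runs over the pairings of the leaves in which no pair is attached to a
single vertex, $w_N(\pi)$ is the weight of $\pi$ in the word obtained by
replacing every leaf by $W_N$, and
\begin{equation}\label{api}
0\le a_\pi\le A^k\prod G(x_i-x_j).
\end{equation}
The product has one factor for each pair of $\pi$ which joins a tree
$\bullet$ at a base vertex $i$ to a tree $\bullet$ at another base vertex
$j$.
\end{lemma}

\begin{proof}
Once the trees are expanded, $\wick\Wa$ is an integral, over the times and
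the positions of the inner vertices, of a polynomial in the entries of
$Z$. In this polynomial, the entries attached to a given vertex, inner or
base, are Wick multiplied. The expectation of a product of Wick monomials
is the sum over the pairings with no pair inside a monomial
\cite[Chapter 3]{Ja}. By \eqref{cov}, each pair contributes the same index
factor as for $W_N$, together with a scalar factor between $0$ and $G$.
Summing over the matrix indices gives $w_N(\pi)$.

We bound the scalar factors by $G$ and then integrate over the times. This
turns the kernel $e^{-s}p_s$ on each edge of a tree into $G$. Thus $a_\pi$
is at most the integral, over the positions of the inner vertices, of a
graph with a factor $G$ on each edge.

We integrate these positions one at a time, children before parents. When
the turn of a vertex comes, it is joined to the remaining vertices by the
edge to its parent and by at most three pairs of $\pi$. None of these
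edges is a loop. By H\"older's inequality, the integral over its position
is at most $\max_{1\le u\le4}\|G\|_u^u\le A$, wherever the other vertices
are. We erase these edges and continue. In the end only the edges between
base vertices are left.
\end{proof}

Suppose that there are $r$ base vertices, each with one tree, and that
$x_j$ is integrated against $f_j$. The edges left in \eqref{api} are then
disjoint, and
$\iint|f_i(x)|G(x-y)|f_j(y)|\le\|f_i\|_1\|G\|_{10}\|f_j\|_{10/9}$. Hence
\begin{equation}\label{smear}
\int a_\pi(x_1,\dots,x_r)\prod_j|f_j(x_j)|\le A^{k+r}\prod_j|f_j| .
\end{equation}

\subsection{Diagrams of given genus}
Fix an observable $O$ as in \eqref{obs}. Let $\alpha_{k,g}$ be the sum of
the amplitudes $I^\Lambda(\m)$ over the diagrams with $k(\m)=k$ and
$g(\m)=g$, and let $\beta_{k,g}$ be the sum of their absolute values.

\begin{proposition}\label{maps}
We have $\nu_k(O)=(-1)^k\sum_g\alpha_{k,g}N^{-2g}$. Moreover,
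\begin{equation}\label{beta}
\sum_{g\ge0}\beta_{k,g}\,(k+r)^{-2g}\le A^{k+r}\prod_j|f_j| .
\end{equation}
\end{proposition}

\begin{proof}
The first statement is 't Hooft's counting, which we recall. We expand
\eqref{feyn} by Wick's formula. The counterterms in $V$ remove the loops
at the quartic vertices, and the denominator removes the components
without a root vertex. A ribbon graph with $E$ edges and $F$ faces comes
with the factor $N^{k-b-E+F}$, which is $N^{-2g(\m)}$ by Euler's formula.
Since every component is rooted, a diagram has $4^kk!$ distinct
labellings, and this cancels the factor $1/(4^kk!)$ of the exponential.

To prove \eqref{beta}, choose in each diagram a spanning forest with one
root vertex in each of its components, and cut all the other edges. We get
$r$ trees, one for each labelled half-edge, with $k$ inner vertices in
total, and a pairing $\pi$ of their $2k+r$ leaves. These data determine
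$\m$, and there are at most $2^{k+r}7^k$ choices for the trees.
Contracting the forest removes $k$ edges and does not change the faces, so
that $w_M(\pi)=M^{-2g(\m)}$ for every integer $M\ge1$. The integration
performed in Lemma \ref{word} and \eqref{smear} gives
$|I^\Lambda(\m)|\le A^{k+r}\prod_j|f_j|$. It remains to apply \eqref{gue}
with $M=k+r$ in place of $N$.
\end{proof}

\section{Operator norms of the truncated solution}\label{secnorm}

From now on we fix an even integer $q\ge16$ and we truncate at the order
$$n=\lfloor N/q\rfloor .$$
The derivative of $\Phi\mapsto\wick{\Phi^3}$ at $\Psi$ acts at each point
$x$ by
$$HD=\Psi^2D+\Psi D\Psi+D\Psi^2-2\sigma D-\sigma\tr D .$$
The next proposition says that $H$ is a bounded quadratic form, up to an
exponentially small error and although $\sigma$ diverges. It is essential
that the bound hold for all $D$ simultaneously, since we shall apply it to
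a field which depends on $\Psi$.

\begin{proposition}\label{norms}
There is a universal constant $A_0$ such that the following holds for
$\l\in[0,\l_0]$. Let $\psi:\Lambda\to[0,1]$ be supported in a cell. There
exists a stationary process $K'\ge0$ such that at each time, with
$K=A_0+K'$,
\begin{align}
&\Big|\int\psi\tr(D\,HD)\Big|\le K\|D\|^2_{H^{3/4}}
\qquad\text{for all }D\in\Fa,\label{n1}\\
&\sup_x\big\|(1-\Delta)^{-1/4}(\psi\Psi)(x)\big\|_\op\le K,\label{n2}\\
&\|K'\|_{L^q}+\big\|\,\|\psi R\|_{H^{-1}}\big\|_{L^q}\le Ce^{-cN}.
\label{n3}
\end{align}
Moreover, $\big\|\,\|\Psi(f)\|_\op\big\|_{L^q}\le CN^{1/q}|f|$ for every
$f$. The constants $C,c$ depend only on $q$, and $\l_0$ does not depend on
$q$.
\end{proposition}

We first treat each order in $\l$ separately. Write
$H=\sum_{k=0}^{2n}(-\l)^kH_k$, where
$$H_kD=\sum_{\substack{i+j=k\\ i,j\le n}}
\big(\Phi_i\Phi_jD+\Phi_iD\Phi_j+D\Phi_i\Phi_j\big)
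-1_{k=0}\,\sigma(2D+\tr D).$$
The operator $S_k=(1-\Delta)^{-3/8}\psi H_k(1-\Delta)^{-3/8}$ is
self-adjoint on the complexification $\ell^2(\Lambda)\otimes M_N(\C)$ of
$\Fa$. We set
$$K_k=\|S_k\|_\op
+1_{k\le n}\sup_x\big\|(1-\Delta)^{-1/4}(\psi\Phi_k)(x)\big\|_\op .$$

\begin{lemma}\label{orders}
Let $p\ge10$ be even and suppose that $p(k+1)\le4N$. Then
$$\E\|\Phi_k(f)\|_\op^p\le NA^{p(k+1)}|f|^p,\qquad
\E K_k^p\le N^2A^{p(k+1)}.$$
If $N\ge q$ and $n\le j\le3n$, then
$\E\|\psi R_j\|^q_{H^{-1}}\le A^{q(j+1)}$.
\end{lemma}

\begin{proof}
In each case we expand a moment into words and apply Lemma \ref{word}.
There will be at most $10N$ leaves, so that \eqref{gue} is available.

{\it Smeared fields.} We have $\|\Phi_k(f)\|_\op^p\le N\tr\Phi_k(f)^p$.
The trace is a sum of at most $7^{pk}$ words with $p(2k+1)$ leaves, and
the first bound follows from \eqref{smear} and \eqref{gue}.

{\it The supremum.} Let $v=(1-\Delta)^{-1/8}(\psi\Phi_k)$. By
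\eqref{kernels} and H\"older's inequality,
$$\sup_x\big\|(1-\Delta)^{-1/8}v(x)\big\|_\op
\le A\Big(\int\|v(y)\|_\op^{10}dy\Big)^{1/10}.$$
Now $v(y)=\Phi_k(f_y)$ with $f_y=\psi\,G_{1/8}(y-\cdot)$. Since a cell has
volume one, $|f_y|\le2\|f_y\|_{10/9}\le A$, and
$\int\|f_y\|_{10/9}^{10/9}dy\le A$. Therefore $\int|f_y|^{10}dy\le A$. By
Minkowski's inequality and the first bound, the supremum has $L^p$ norm at
most $N^{1/p}A^{k+1}$.

{\it The Hessian.} Since $p$ is even, $\|S_k\|_\op^p$ is at most the trace
of $S_k^p$, which equals
$$\int\prod_{i=1}^p\psi(x_i)G_{3/4}(x_i-x_{i+1})\
\Tr_{M_N(\C)}\big(H_k(x_1)\cdots H_k(x_p)\big)\,dx_1\cdots dx_p ,$$
with $x_{p+1}=x_1$. The operator $H_k(x)$ is a sum of at most $3(k+1)7^k$
maps of one of the forms
$$D\mapsto\Phi_T\Phi_{T'}D,\qquad D\mapsto\Phi_TD\Phi_{T'},\qquad
D\mapsto D\Phi_T\Phi_{T'},$$
with $|T|+|T'|=k$, Wick ordered when $T=T'=\bullet$. Indeed
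$\E Z^2=\sigma$ and $\E[ZDZ]=\sigma\tr D$ for deterministic $D$, so that
the Wick ordering produces exactly the counterterms of $H_0$.

The trace on $M_N(\C)$ of a map $D\mapsto XDY$ is $N^2\tr X\tr Y$. Hence
the trace under the integral is $N^2$ times a sum of at most $A^{p(k+1)}$
expressions $\wick\Wa$. Each has $p$ base vertices carrying two trees,
$pk$ inner vertices and $p(2k+2)$ leaves. After \eqref{api}, each $x_i$
appears in two factors $G_{3/4}$ and in at most two factors $G$, always
together with another variable. We integrate $x_p,\dots,x_1$ successively
over the cell. By H\"older's inequality, each integration costs at most
$$(1+\|G_{3/4}\|_3)^2(1+\|G\|_6)^2\le A .$$
Summing over the pairings with \eqref{gue}, we find
$\E\|S_k\|_\op^p\le N^2A^{p(k+1)}$.

{\it The remainder.} We have
$$\|\psi R_j\|_{H^{-1}}^2=\iint\psi(x)\psi(y)G(x-y)
\tr\big(R_j(x)R_j(y)\big)\,dx\,dy .$$
The power $q/2$ of this quantity involves at most $A^{q(j+1)}$ expressions
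$\wick\Wa$. Each has $q$ base vertices carrying three trees, $qj$ inner
vertices and $q(2j+3)\le9N$ leaves. After \eqref{api}, each base point
appears in at most four factors $G$, and its integration over the cell
costs at most $(1+\|G\|_4)^4$. We conclude again by \eqref{gue}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{norms}]
Inequalities \eqref{n1} and \eqref{n2} hold with $\sum_k\l^kK_k$ in place
of $K$. Assume first that $N\ge q$. Let $A_1$ be the constant of Lemma
\ref{orders}, take $\l_0\le1/(4A_1)$, and define
$$K'=\sum_{k=0}^{2n}\l^kK_k\,1_{\{K_k>(2A_1)^{k+1}\}} .$$
Then $\sum_k\l^kK_k\le4A_1+K'$, and we put $A_0=4A_1$.

For each $k\le2n$, let $p$ be the smallest multiple of $q$ such that
$p(k+1)\ge N$. Then $p(k+1)\le N+q(2n+1)\le4N$, and Lemma \ref{orders}
gives
\begin{align*}
\E\big[K_k^q1_{\{K_k>(2A_1)^{k+1}\}}\big]
&\le(2A_1)^{(q-p)(k+1)}\,\E K_k^p\\
&\le(2A_1)^{q(k+1)}N^22^{-N}.
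\end{align*}
Thus $\|K'\|_{L^q}\le4A_1(N^22^{-N})^{1/q}$. The same lemma bounds the
$L^q$ norm of $\|\psi R\|_{H^{-1}}$ by
$\sum_{j\ge n}(A_1\l)^{j+1}\le2^{-n}$. Used with $p=q$, it also gives the
bound on $\Psi(f)$.

If $N<q$, then $n=0$ and we take $K'=K_0$. The proof of Lemma \ref{orders}
with $p=q$ involves at most $3q$ leaves. It therefore bounds all the
required moments by constants depending only on $q$, which is enough since
$N<q$.
\end{proof}

\section{Stability of the Schwinger--Dyson equation}\label{secstab}

We now compare the true solution with the truncated one. Let
$(\Phi(t))_{t\ge0}$ solve \eqref{lang}, with $\Phi(0)$ distributed
according to $\mu^{N,\Lambda}_\l$ and independent of $B$. We put
$\omega(x)=e^{-\dist(x,0)/4}$ and
$$D=\Phi-\Psi,\qquad\Ea(t)=\int\omega\tr D(t)^2 .$$

\begin{theorem}\label{stab}
For $\l\in[0,\l_0]$, there are constants $C,c>0$ depending only on $q$ such
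that
$$\limsup_{t\to\infty}\|\Ea(t)\|_{L^{q/8}}\le Ce^{-cN}.$$
\end{theorem}

The proof uses the following deterministic bound on the term which is
cubic in $D$.

\begin{lemma}\label{cubic}
If \eqref{n2} holds, then for every $D\in\Fa$,
$$\Big|\int\psi\tr(\Psi D^3)\Big|
\le AK\,\|D\|_4^2\,\|D\|_2^{1/2}\,\|D\|_{H^1}^{1/2}.$$
\end{lemma}

\begin{proof}
Put $F=D^3$. The left hand side is at most $K\|(1-\Delta)^{1/4}F\|_1$. Set
$u=\|F\|_1$ and $u'=u+\sum_i\|\nabla_iF\|_1$. H\"older's inequality,
applied to the three terms of the discrete Leibniz rule for $\nabla_iF$,
gives
$$u\le\|D\|_2\|D\|_4^2,\qquad u'\le A\|D\|_{H^1}\|D\|_4^2 .$$
We have $\|F(\cdot+y)-F\|_1\le\sum_i|y_i|\,\|\nabla_iF\|_1$, and each
coordinate of the random walk generated by $\Delta$ has variance $2s$ at
time $s$. Hence $\|F-e^{-s(1-\Delta)}F\|_1\le A\min(u,\sqrt s\,u')$.
Finally, $(1-\Delta)^{1/4}F$ is a constant multiple of
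$\int_0^\infty s^{-5/4}(F-e^{-s(1-\Delta)}F)\,ds$. Splitting this integral
at $s=(u/u')^2$ yields $\|(1-\Delta)^{1/4}F\|_1\le A\sqrt{uu'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
The noise cancels in the difference of \eqref{lang} and \eqref{langpsi}.
Thus $D$ is differentiable and
$$\partial_tD=-(1-\Delta)D
-\l\big(HD+\Psi D^2+D\Psi D+D^2\Psi+D^3\big)-R .$$
Let $\mathcal D=\int\omega\tr\big(D^2+\sum_i(\nabla_iD)^2\big)$. We have
$|\nabla_i\omega|\le0.3\,\omega$ and
$\omega(x)\le1.3\,\omega(x+\e e_i)$. A summation by parts and the
Cauchy--Schwarz inequality give
$\langle\omega D,(1-\Delta)D\rangle\ge\mathcal D/2$.

Next we localize. Let $\omega_a$ be the maximum of $\omega$ on the cell
$Q_a$, and let $\psi_a=1_{Q_a}\omega/\omega_a$, so that
$\omega=\sum_a\omega_a\psi_a$ and $0\le\psi_a\le1$. Put
$$D_a(x)=\big(1-\dist(x,Q_a)\big)_+\,D(x),$$
which coincides with $D$ on $Q_a$. The cutoff functions are
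$1$-Lipschitz. Their supports have bounded diameter and bounded overlap,
and $\omega$ is comparable to $\omega_a$ near $Q_a$. Hence there is a
universal constant $A_2$ such that
\begin{equation}\label{overlap}
\begin{gathered}
\sum_a\omega_a\|D_a\|_{H^1}^2\le A_2\mathcal D,\qquad
\sum_a\omega_a\|D_a\|_4^4\le A_2\int\omega\tr D^4,\\
\|D_a\|_2^2\le A_2\|D_a\|_4^2,\qquad\sum_a\omega_a\le A_2 .
\end{gathered}
\end{equation}
Since $H$ acts pointwise, the scalar product of the equation with
$\omega D$ gives
\begin{equation}\label{energy}
\tfrac12\Ea'\le-\tfrac12\mathcal D-\l\int\omega\tr D^4+\sum_a\omega_aJ_a,
\end{equation}
where
$$J_a=\l\Big|\int\psi_a\tr(D_a\,HD_a)\Big|
+3\l\Big|\int\psi_a\tr(\Psi D_a^3)\Big|+|\langle\psi_aR,D_a\rangle| .$$

Let $K_a=A_0+K_a'$ be given by Proposition \ref{norms} for $\psi=\psi_a$,
let $\rho_a=\|\psi_aR\|_{H^{-1}}$, and put $\delta=1/(16A_2)$. We use
\eqref{n1} together with
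$\|D_a\|^2_{H^{3/4}}\le\|D_a\|_{H^1}^{3/2}\|D_a\|_2^{1/2}$, then Lemma
\ref{cubic}, and Young's inequality. The three terms of $J_a$ are bounded
respectively by
\begin{align*}
&\delta\|D_a\|_{H^1}^2+A\l^4K_a^4\|D_a\|_2^2,\\
&\delta\l\|D_a\|_4^4+A\l K_a^2\|D_a\|_2\|D_a\|_{H^1}\\
&\qquad\le\delta\l\|D_a\|_4^4+\delta\|D_a\|_{H^1}^2
+A\l^2K_a^4\|D_a\|_2^2,\\
&\delta\|D_a\|^2_{H^1}+A\rho_a^2 .
\end{align*}
It remains to absorb $A\l^2K_a^4\|D_a\|_2^2$. We write
$K_a^4\le8A_0^4+8K_a'^4$. The contribution of $A_0$ is at most
$\delta\|D_a\|_{H^1}^2$ if $\l_0$ is below a universal constant. The
contribution of $K'_a$ is absorbed by the quartic term, since by
\eqref{overlap}
$$A\l^2K_a'^4\|D_a\|_2^2\le\delta\l\|D_a\|_4^4+A\l^3K_a'^8 .$$
Altogether,
$$J_a\le4\delta\|D_a\|_{H^1}^2+2\delta\l\|D_a\|_4^4+A(K_a'^8+\rho_a^2).$$
We insert this in \eqref{energy} and use \eqref{overlap} and
$\Ea\le\mathcal D$, to get
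$$\Ea'\le-\tfrac12\Ea+\Xi,\qquad\Xi=A\sum_a\omega_a(K_a'^8+\rho_a^2).$$
By \eqref{n3}, $\|\Xi(t)\|_{L^{q/8}}\le Ce^{-cN}$ for all $t$. Gronwall's
lemma and Minkowski's inequality give
$$\|\Ea(t)\|_{L^{q/8}}\le e^{-t/2}\|\Ea(0)\|_{L^{q/8}}+2Ce^{-cN}.$$
For fixed $N$ and $\Lambda$, the variable $\Ea(0)$ has finite moments, and
the theorem follows.
\end{proof}

\section{Application to the asymptotics of the model}\label{secasym}

We first show that the perturbation series, stopped at an order
proportional to $N$, is exponentially accurate.

\begin{theorem}\label{pert}
Let $O$ be an observable of degree $r$ and let $n=\lfloor N/(16r)\rfloor$.
For $\l\in[0,\l_0]$, all $N$ and all $\Lambda$,
$$\Big|\mu^{N,\Lambda}_\l(O)-\sum_{k\le n}\l^k\nu_k(O)\Big|\le Ce^{-cN}.$$
\end{theorem}

\begin{proof}
Take $q=16r$. By the Cauchy--Schwarz inequality,
$$\|D(f_j)\|_\op^2\le N\tr D(f_j)^2
\le N\Big(\int f_j^2/\omega\Big)\Ea\le CN\Ea .$$
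Replacing the factors of $O$ one at a time, we deduce that
$$|O(\Phi)-O(\Psi)|\le C\sqrt{N\Ea}\,
\Big(\sqrt{N\Ea}+\sum_j\|\Psi(f_j)\|_\op\Big)^{r-1}.$$
The law of $\Phi(t)$ is $\mu^{N,\Lambda}_\l$ and the law of $\Psi(t)$ does
not depend on $t$. We take expectations and let $t\to\infty$. H\"older's
inequality, Theorem \ref{stab} and the last statement of Proposition
\ref{norms} give
$$|\mu^{N,\Lambda}_\l(O)-\E O(\Psi)|\le Ce^{-cN},$$
the powers of $N$ being absorbed in the exponential.

Now $\E O(\Psi)$ is a polynomial in $\l$ of degree at most $rn$. By
Proposition \ref{trees}, its coefficient of order $k\le n$ is $\nu_k(O)$.
There are no other coefficients if $n=0$. If $n\ge1$, the coefficient of
order $k\le rn$ is a sum of at most $2^{k+r}7^k$ words with $2k+r\le10N$
leaves. By \eqref{smear} and \eqref{gue}, it is bounded by $CA^k$. If
$A\l_0\le1/2$, the orders $k>n$ contribute at most $C2^{-n}$.
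\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{beta} and the inequality $(k+r)^{2g}\le(2g)!\,e^{k+r}$, we can
choose $\l_0$ so that, for $|\l|\le\l_0$,
\begin{equation}\label{genus}
|\l|^k\beta_{k,g}\le C\,(2g)!\,2^{-k}.
\end{equation}
This proves the absolute convergence of \eqref{series}. In the same way,
if $k+r\le N$,
\begin{equation}\label{tail}
|\l|^k\sum_{g\ge h}\beta_{k,g}N^{-2g}
\le C(A|\l|)^k\Big(\frac{k+r}N\Big)^{2h}
\le C\,\frac{(2h)!}{N^{2h}}\,2^{-k}.
\end{equation}

If $N<16r$, there are finitely many pairs $(N,h)$, and all the terms in
the statement are bounded by Theorem \ref{pert} and \eqref{genus}. Assume
therefore that $N\ge16r$, so that $n+r\le N$. By Proposition \ref{maps},
\begin{multline*}
\Big|\sum_{k\le n}\l^k\nu_k(O)-\sum_{g<h}N^{-2g}O_g^\Lambda(\l)\Big|\\
\le\sum_{k\le n}\sum_{g\ge h}\l^k\beta_{k,g}N^{-2g}
+\sum_{k>n}\sum_{g<h}\l^k\beta_{k,g}N^{-2g}.
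\end{multline*}
Put $u_g=(2g)!\,N^{-2g}$. The first sum is at most $Cu_h$ by \eqref{tail}.
The sequence $(u_g)$ is log-convex, so that $u_g\le1+u_h$ for $g<h$. By
\eqref{genus} and $h\le N$, the second sum is at most $CN2^{-n}(1+u_h)$.
Together with Theorem \ref{pert}, this completes the proof.
\end{proof}

\section{Application to the continuum field}\label{seccont}

\subsection{Removing the cutoffs}
The bounds \eqref{kernels} also hold on $\R^2$. So do \eqref{beta} and
\eqref{genus}, which follow from them.

\begin{proof}[Proof of Theorem \ref{maincont}]
In view of Theorem \ref{main}, we only need to show that
$O^\Lambda_g(\l)\to O_g(\l)$. By \eqref{genus}, it suffices to prove that
each amplitude $I^\Lambda(\m)$ converges to its analogue on $\R^2$.

Let $G^{(\delta)}=\int_\delta^{1/\delta}e^{-t}p_t\,dt$. For $1\le u\le10$,
the norm $\|G-G^{(\delta)}\|_u$ goes to zero with $\delta$, uniformly in
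$\Lambda$ and also on $\R^2$. Our bound on an amplitude is multilinear in
the kernels placed on the edges. Replacing $G$ by $G^{(\delta)}$ therefore
changes the amplitude by a quantity which goes to zero with $\delta$,
uniformly in $\Lambda$.

For fixed $\delta$, the local limit theorem for the random walk shows that
$G^{(\delta)}$ converges locally uniformly to its continuum analogue. It
is also bounded by a constant times $e^{-\dist(x,0)}$. The test functions
have compact support, and every quartic vertex is connected to one of the
points $x_j$. The amplitude is thus a Riemann sum whose integrand decays
exponentially in all its variables, and it converges by dominated
convergence.
\end{proof}

\subsection{The planar field}
Let $\mathcal A$ be the free unital $*$-algebra generated by self-adjoint
symbols $\phi(f)$ which depend linearly on the real function
$f\in C_c(\R^2)$. For $\l\in[0,\l_0]$, we define a linear form $\tau_\l$
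on $\mathcal A$ by $\tau_\l(1)=1$ and
$$\tau_\l\big(\phi(f_1)\cdots\phi(f_r)\big)=O_0(\l),\qquad
O=\tr\big(\Phi(f_1)\cdots\Phi(f_r)\big).$$

\begin{corollary}
The form $\tau_\l$ is a tracial state, invariant under the Euclidean
motions of $\R^2$. It has the following properties.
\begin{enumerate}
\item For every $P\in\mathcal A$, there is a constant $C$ such that
$$\limsup_{\e\to0,\ L\to\infty}
\mu_\l^{N,\Lambda}\big(|\tr P(\Phi)-\tau_\l(P)|^2\big)\le CN^{-2}.$$
\item In the GNS representation, $\phi(f)$ is a bounded operator, of norm
at most $A|f|$.
\item For $f\ne0$ and $\l>0$ small enough, $\phi(f)$ is not semicircular.
More precisely,
$$\tau_\l(\phi(f)^4)-2\tau_\l(\phi(f)^2)^2
=-\l\int_{\R^2}(G*f)^4+O(\l^2).$$
\end{enumerate}
\end{corollary}

\begin{proof}
Positivity and traciality pass to the limit in Theorem \ref{maincont}.
Euclidean invariance holds for each amplitude.

A diagram with two root vertices has $g=0$ exactly when it is the disjoint
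union of two planar diagrams. The leading term for $\tr P\,\tr P^*$ is
therefore $|\tau_\l(P)|^2$, and Theorem \ref{maincont} with $h=1$ gives
the first point.

Keeping the term $g=0$ in \eqref{beta} and summing over $k$, we get
$|\tau_\l(\phi(f)^r)|\le(A|f|)^r$ for all $r$. Since $\tau_\l$ is a
tracial state, this gives the second point.

For the last one, the terms of order zero cancel. At order one, the four
half-edges of the quartic vertex must be joined to the root vertex. This
is impossible for $r=2$, and for $r=4$ there is exactly one planar way to
do it. Its amplitude is $\int(G*f)^4$, which is positive.
\end{proof}

\end{document}
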